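\documentclass[a4paper]{amsart}
\usepackage{fullpage,amssymb,amsmath}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{cor}[dfn]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[dfn]{Remark}
\newtheorem{exa}[dfn]{Example}
\newtheorem{qst}[dfn]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\partial}
\newcommand{\ideal}[1]{\langle#1\rangle}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\OG}{O}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sing}{Sing}
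\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Symmetric Saito matrices]{Symmetric Saito matrices and\\ discriminants of reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The discriminant of a finite Coxeter group is a weighted homogeneous free divisor with a symmetric Saito matrix. We prove the converse. Equivalently, Coxeter discriminants are the only weighted homogeneous free divisors whose Jacobian ideal is self-dual, and the only ones whose Saito matrix presents a Gorenstein ring. We assume no multiplication, flatness or real structure, and nothing about the singularities of the divisor. The proof rests on a uniformization theorem for weighted homogeneous branched covers. It also characterizes the discriminants of irreducible complex reflection groups, and gives a numerical criterion for finiteness of monodromy.
\end{abstract}

\maketitle
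\tableofcontents

\section*{Introduction}

The discriminants of finite Coxeter groups were among the first known free divisors. Let $W$ be such a group, acting on $V\cong\CC^\ell$, and let $J$ be the Jacobian matrix of its basic invariants in orthonormal coordinates. V.I.~Arnol'd and K.~Saito found that the columns of $JJ^t$, read as vector fields on $V/W$, are a basis of the module $\Der(-\log D)$ of vector fields tangent to the discriminant $D$ (see \cite{Arn76,Sai80}). Thus $D$ is a free divisor with two further properties: it is weighted homogeneous, and it has a symmetric Saito matrix. The cokernel of this matrix is a Gorenstein ring. It defines the partial normalization of $D$ studied by Granger, Mond and Schulze \cite{GMS12}.

Each of the two properties is common on its own. Free arrangements and linear free divisors are homogeneous, and the discriminant of every isolated hypersurface singularity has a symmetric Saito matrix (see \cite[\S3]{MS13}). Our main result is that together they force the existence of a Coxeter group.

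Weighted homogeneity always refers to positive weights. We write $J_D$ for the Jacobian ideal in the local ring $\OO_D$ of $D$ at the origin. Its dual is Saito's module of logarithmic residues \cite{GS14}. We call an $\OO_D$-module a \emph{ring} if it admits the structure of a commutative $\OO_D$-algebra with unit.

\begin{thm}\label{main}
Let $D\subset\CC^\ell$ be a weighted homogeneous free divisor, and let $L$ be a Saito matrix of the germ $(D,0)$. The following are equivalent.
\begin{enumerate}
\item\label{m1} $D$ is the discriminant of a finite Coxeter group acting on $\CC^\ell$, possibly with non-zero fixed vectors.
\item\label{m2} The germ $(D,0)$ has a symmetric Saito matrix.
\item\label{m3} $J_D\cong\Hom_{\OO_D}(J_D,\OO_D)$.
\item\label{m4} Both $\coker L$ and $\coker L^t$ are rings.
\item\label{m5} One of $\coker L$ and $\coker L^t$ is a Gorenstein ring.
\end{enumerate}
\end{thm}

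In particular these divisors are the products of a smooth space with discriminants of types $A_n$, $B_n$, $D_n$, $E_6$, $E_7$, $E_8$, $F_4$, $H_3$, $H_4$ and $I_2(k)$. The substance of the theorem is that \eqref{m2} implies \eqref{m1}. The matrix in \eqref{m2} need not be homogeneous.

The closest earlier results are due to Givental \cite[Thm.~14]{Giv90} and Hertling \cite[Thms.~18.3, 19.3]{Her99}. An irreducible germ of a simple F-manifold whose tangent space is a Frobenius algebra comes from a Coxeter group. From this Hertling deduced Dubrovin's conjecture on generically semisimple Frobenius manifolds with positive weights. These results start from an integrable multiplication on the tangent bundle. In general a symmetric Saito matrix does not provide one, as the first of the following examples shows.

\begin{exa}\label{examples}\
\begin{enumerate}
\item\label{four} Let $h=xy(x-y)(x-zy)$ and $c=z(z-1)$. The columns of
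\[
K=\begin{pmatrix}zx(x-y)&0&cx\\0&-y(x-y)&cy\\cx&cy&0\end{pmatrix}
\]
are tangent to $D=\{h=0\}$, and $\det K=c^2h$. So $K$ is a symmetric Saito matrix at $(0,0,z_0)$ for $z_0\ne0,1$. The entries of its adjugate generate $\ideal{x,y}^2$, which needs three generators, while the last row of the adjugate lies in $\ideal{x,y}^3$. Hence the rank condition of \cite[Def.~3.1]{GMS12} fails, and $\coker K$ is not a ring by \cite[Thm.~3.4]{MP89}. As $D$ is homogeneous for the weights $(1,1,0)$, Theorem~\ref{main} fails as soon as one weight is allowed to vanish.
\item For a Coxeter arrangement $\coker L^t$ is a ring, by \cite[Thm.~0.1]{GMS12}. Three concurrent lines are not a Coxeter discriminant, so both halves of \eqref{m4} are needed.
\end{enumerate}
\end{exa}

When the symmetric matrix is itself homogeneous, it is determined as well.

\begin{cor}\label{matrix}
Give $x_1,\dots,x_\ell$ positive weights $w_1,\dots,w_\ell$. Let $K=(K^{ij})$ be a symmetric matrix of polynomials without constant terms, with $K^{ij}$ homogeneous of degree $w_i+w_j-d$. Assume that $h=\det K$ is non-zero and squarefree, and that
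\begin{equation}\label{boundary}
\sum_jK^{ij}\p_{x_j}(h)\in\ideal{h},\quad i=1,\dots,\ell.
\end{equation}
Then there are a finite Coxeter group $W\subset\OG_\ell(\RR)$ and basic invariants $p_j\in\CC[y_1,\dots,y_\ell]^W$ of degrees $2w_j/d$ such that
\[
K^{ij}(p_1,\dots,p_\ell)=\sum_k\p_{y_k}(p_i)\,\p_{y_k}(p_j).
\]
In particular, the contravariant metric $K$ is flat.
\end{cor}

Equation \eqref{boundary} is the one by which Sartori and Talamini \cite{ST91} proposed to find orbit spaces without knowing the groups. It also underlies the work of Bakry, Orevkov and Zani \cite{BOZ21} on diffusion operators with polynomial eigenfunctions.

The difficulty in Theorem~\ref{main} lies in the singular locus of $D$. On the double cover branched along $D$, a symmetric Saito matrix becomes a holomorphic Riemannian metric outside codimension $2$. This observation was used by Soukhanov \cite{Sou14} in the setting of \cite{BOZ21}. However, the uniformization theorems for singular Fano varieties and pairs \cite{GKP22,Dai25} assume klt singularities, and the double cover in Example~\ref{examples}.\eqref{four} is not klt. We never examine the singular locus. Instead we apply the standard technique of forcing tensors to vanish by comparing slopes, set up in Section~\ref{slopes} after the preliminaries of Section~\ref{review}. In Section~\ref{unif} we show that a connection on a tangent bundle with positive slopes produces a finite group. In Section~\ref{symm} we show that symmetry forces positivity. The reason is that a subbundle of $1$-forms violating positivity is isotropic. The reflections therefore act trivially on it, and it comes from the $1$-forms on $\CC^\ell$, whose weights are positive.

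In Section~\ref{complex} we turn to complex reflection groups. Let $D=\{h_1\cdots h_r=0\}$ be any reduced weighted homogeneous hypersurface in $\CC^\ell$, $\ell\ge2$, with irreducible $h_i$. Choose integers $m_i\ge2$, and set
\begin{equation}\label{cover}
Y=\{(x,t)\in\CC^\ell\times\CC^r\mid t_i^{m_i}=h_i(x)\text{ for all }i\},\qquad
\kappa=\sum_{j=1}^\ell w_j-\sum_{i=1}^r\Bigl(1-\frac1{m_i}\Bigr)\deg h_i.
\end{equation}
Let $Y^\circ\subset Y$ be the preimage of $\CC^\ell\setminus\Sing D$.

\begin{thm}\label{crg}
Assume that there are $\ell$ homogeneous logarithmic $1$-forms along $D$ of degrees $\le0$ which are linearly independent at a general point.
\begin{enumerate}
\item\label{c1} Let $D$ be irreducible. Then $(D,m)$ is the discriminant of a finite complex reflection group if and only if $\kappa>0$ and the tangent bundle of $Y^\circ$ admits a holomorphic connection.
\item\label{c2} Let $\nabla$ be a $\CC^*$-invariant flat torsion-free connection on $\CC^\ell\setminus D$ whose pull-back extends holomorphically to $Y^\circ$, and whose linear monodromy group $G$ is irreducible. Then $G$ is finite if and only if $\kappa>0$. In this case $(D,m)$ is the discriminant of $G$.
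\end{enumerate}
\end{thm}

Here freeness of $D$ is part of the conclusion. Every irreducible complex reflection group of rank $\ge2$ occurs in \eqref{c2}. Flat torsion-free connections with poles along $D$ are the uniformization equations of K.~Saito \cite{Sai77}; see \cite{Sek10} for examples, and \cite{CHL05} for the case of Dunkl connections on arrangement complements. For the curve $x^a=y^b$ with $a,b$ coprime, the inequality $\kappa>0$ is Schwarz's condition $1/a+1/b+1/m>1$.

\section{Review of free divisors and reflection groups}\label{review}

\subsection{Notation}

Let $X=\CC^\ell$ and $R=\CC[x_1,\dots,x_\ell]$, graded by positive integers $w_j$, with Euler field $E=\sum_jw_jx_j\p_{x_j}$. A tensor has degree $n$ if $\Lie_E$ multiplies it by $n$. Thus $\deg\p_{x_j}=-w_j$. Let $h=h_1\cdots h_r$ be a reduced weighted homogeneous polynomial with irreducible factors $h_i$, defining $D=D_1\cup\dots\cup D_r$. For $\ell=1$ our statements are trivial, and we assume $\ell\ge2$.

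A finite group $G\subset\GL(V)$ is generated by reflections exactly if $\CC[V]^G$ is a polynomial ring \cite{ST54}. Given $m=(m_1,\dots,m_r)$, we say that $(D,m)$ is \emph{the discriminant of $G$} if there is an algebraic isomorphism $V/G\cong X$, preserving the origin, such that the quotient map $p\colon V\to X$ is branched exactly along $D$, with ramification index $m_i$ over $D_i$. In this case $D$ is free, and $\Der(-\log D)$ is the module of $G$-invariant vector fields on $V$ (see \cite[Ch.~6]{OT92}). For Coxeter groups all $m_i$ equal $2$, and we omit $m$.

\subsection{Self-duality}

In this subsection $(D,0)$ is any germ of a free divisor, and $\OO=\OO_{X,0}$. A \emph{Saito matrix} is a matrix whose columns are the coefficients of a basis of $\Der(-\log D)$. By Saito's criterion \cite[(1.8)]{Sai80}, a square matrix with logarithmic columns is a Saito matrix exactly if its determinant is a reduced equation of $D$. For a Saito matrix $L$ we have
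\begin{equation}\label{cokernels}
\coker L\cong J_D,\qquad\coker L^t\cong\Ext^1_\OO(J_D,\OO)\cong J_D^\vee:=\Hom_{\OO_D}(J_D,\OO_D).
\end{equation}
Both are maximal Cohen--Macaulay fractional ideals, and each is the dual of the other.

\begin{lem}\label{selfdual}
The germ $(D,0)$ has a symmetric Saito matrix if and only if $J_D\cong J_D^\vee$.
\end{lem}

\begin{proof}
One direction is clear from \eqref{cokernels}. For the other, recall that a logarithmic vector field not vanishing at $0$ splits off a smooth factor, so that $L$ can be taken of the form $L'\oplus(1)$. The hypothesis restricts to $L'$, and the conclusion extends from it. We may therefore assume $L(0)=0$.

Then $L$ and $L^t$ are minimal presentations of isomorphic modules, so $PL^t=LQ$ for invertible matrices $P$ and $Q$. Both $M=LQ$ and $M^t=LP^t$ are Saito matrices. At a smooth point of $D$ the kernels of $M$ and $M^t$ are thus both spanned by the gradient of the equation of $D$, and the adjugate of $M$ is symmetric there. As $D$ is reduced, $C=M^{-1}-(M^t)^{-1}$ is holomorphic. Now
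\[
M+M^t=M\,(2+CM^t),
\]
and the last factor is invertible because $M(0)=0$. So $M+M^t$ is a Saito matrix.
\end{proof}

\begin{lem}\label{rings}
If $J_D$ and $J_D^\vee$ are both rings, or if one of them is a Gorenstein ring, then $J_D\cong J_D^\vee$.
\end{lem}

\begin{proof}
Let $I$ be one of the two modules, and suppose that it is a ring. The ring $\End_{\OO_D}(I)$ lies in the total ring of fractions of $\OO_D$, and hence is commutative. Every endomorphism is therefore $I$-linear, and $\End_{\OO_D}(I)\cong I$. Duality identifies $\End_{\OO_D}(J_D)$ with $\End_{\OO_D}(J_D^\vee)$, which settles the first case. In the second, $I^\vee$ is the canonical module of the semilocal Gorenstein ring $I$, so it is isomorphic to $I$.
\end{proof}

\section{Branched covers and slopes}\label{slopes}

In this section and the next, $D$ need not be free.

\subsection{The cover}

Fix integers $m_i\ge2$. After multiplying all weights by a common factor we have $m_i\mid\deg h_i$. Then $\CC^*$ acts with positive weights on the variety $Y$ of \eqref{cover}. The projection $\pi\colon Y\to X$ is the quotient by a product $\Gamma$ of cyclic groups. Its $i$th generator $\gamma_i$ multiplies $t_i$ by a primitive $m_i$th root of unity.

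At a smooth point of $D$ on $D_i$, choose coordinates $(h_i,u_2,\dots,u_\ell)$. Then $(t_i,u_2,\dots,u_\ell)$ are coordinates on $Y^\circ$ at each point above it. In these coordinates one sees:
\begin{equation}\label{invariant}
\parbox{0.8\textwidth}{The $\gamma_i$-invariant holomorphic $1$-forms are the pull-backs of holomorphic $1$-forms on $X$. The $\gamma_i$-invariant holomorphic vector fields are the lifts of logarithmic vector fields.}
\end{equation}
The complete intersection $Y$ is connected and smooth in codimension $1$, hence normal and irreducible. We call a Zariski open set $U\subset Y^\circ\setminus\{0\}$ \emph{big} if it is stable under $\CC^*\times\Gamma$ and $Y\setminus U$ has codimension $\ge2$. By normality, a homogeneous holomorphic function on $U$ is regular on $Y$. It is constant if its degree is $0$.

\subsection{Slopes}

By a \emph{bundle} we mean a $\CC^*$-equivariant algebraic vector bundle on a big open set, which we shrink as needed. Homomorphisms of bundles are $\CC^*$-equivariant. A connection is \emph{homogeneous} if it is algebraic and $\CC^*$-invariant. We write $T$ for the tangent bundle, and $\OO(n)$ for the trivial line bundle whose invariant sections are the functions of degree $n$. A covariant $k$-tensor of degree $n$ is then a homomorphism $T^{\otimes k}\to\OO(n)$, and
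\begin{equation}\label{omega}
\pi^*\Omega_X^1\cong\bigoplus_j\OO(-w_j).
\end{equation}

Let $Z$ be the normalization of $Y$ in the field obtained by adjoining the roots $z_j=x_j^{1/w_j}$. It is Galois over $X$. The $\CC^*$-action lifts to $Z$ with $\deg z_j=1$, and commutes with the Galois group. It is free away from the vertex, and the quotient $P$ is a normal projective variety, finite over $\mathbb P^{\ell-1}$. The pull-back of a bundle $F$ to $Z$ defines a reflexive sheaf on $P$. Let $\mu(F)$ be its slope with respect to $\OO_P(1)$, normalized by $\mu(\OO(n))=n$.

The Harder--Narasimhan filtration of this sheaf \cite[Thm.~1.6.7]{HL10} is unique, hence Galois invariant. It therefore comes from a filtration of $F$ by subbundles, and for $F=T$ these are $\Gamma$-stable. We write $\mu_{\max}(F)$ and $\mu_{\min}(F)$ for the largest and smallest slopes of the graded pieces. On a normal complex projective variety, tensor products of slope semistable sheaves are semistable modulo torsion \cite[Thm.~3.1.4]{HL10}. This gives the following standard vanishing statement.

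\begin{lem}\label{vanish}
If $\mu_{\min}(F_1)+\dots+\mu_{\min}(F_k)>\mu_{\max}(F)$, then every homomorphism $F_1\otimes\dots\otimes F_k\to F$ is zero.\qed
\end{lem}

A homogeneous connection $\nabla$ on $F$ defines an endomorphism $A=\nabla_E-\Lie_E$ of $F$. The coefficients of its characteristic polynomial have degree $0$, so they are constant.

\begin{lem}\label{trace}
We have $\tr A=\rk F\cdot\mu(F)$.
\end{lem}

\begin{proof}
Passing to the determinant, we may assume that $F$ is a line bundle and $A$ a constant $c$. Let $s\ne0$ be an invariant rational section on $Z$, and write $\nabla s=\beta\otimes s$. Then $\beta$ is invariant and $\beta(E)=c$, so $\beta-c\,dz_1/z_1$ descends to $P$. A general complete intersection curve in $P$ is smooth and avoids the deleted set of codimension $2$. On it, this form has simple poles with residues $\operatorname{ord}(s)-c\operatorname{ord}(z_1)$. The residue theorem gives $\mu(F)=c$.
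\end{proof}

The form $dx_1\wedge\dots\wedge dx_\ell/\prod_it_i^{m_i-1}$ has degree $\kappa$, and has neither zeros nor poles on $Y^\circ$. Hence
\begin{equation}\label{degree}
\mu(T)=\kappa/\ell.
\end{equation}

\subsection{The positive part of the tangent bundle}

\begin{dfn}
Let $T^+\subset T$ be the largest term of the Harder--Narasimhan filtration all of whose graded pieces have positive slope. We call $T$ \emph{positive} if $T^+=T$.
\end{dfn}

Let $N=(T/T^+)^*\subset T^*$ be the annihilator of $T^+$. All graded pieces of $N$ have slope $\ge0$.

At a point of $\{t_i=0\}$, the fiber of $T^+$ is stable under the reflection $\gamma_i$. So either it is tangent to $\{t_i=0\}$, or it contains the eigenvector $\p_{t_i}$. We call $T^+$ \emph{tangent} or \emph{transversal} to $D_i$ accordingly. The alternative is locally constant along $\{t_i=0\}$, and $\Gamma$ permutes the components of this divisor transitively. Hence it depends only on $i$.

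\begin{lem}\label{dichotomy}\
\begin{enumerate}
\item\label{d1} If $T^+$ is transversal to every $D_i$, then $T$ is positive.
\item\label{d2} If $T^+$ is tangent to every $D_i$, then it is annihilated by every homogeneous logarithmic $1$-form of degree $\le0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\gamma_i$ acts trivially on the fiber of a bundle at a fixed point, then averaging produces a local frame of $\gamma_i$-invariant sections.

In case \eqref{d1} this applies to $N$, so $N\subset\pi^*\Omega^1_X$ by \eqref{invariant}. By \eqref{omega} and Lemma~\ref{vanish} this inclusion is zero, that is, $N=0$.

In case \eqref{d2} it applies to $T^+$, which is thus locally spanned by lifts of logarithmic vector fields. A logarithmic $1$-form of degree $n$ therefore defines a homomorphism $T^+\to\OO(n)$. For $n\le0$ it vanishes by Lemma~\ref{vanish}.
\end{proof}

\section{Uniformization}\label{unif}

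This section is devoted to the proof of the following result.

\begin{thm}\label{uniformization}
Assume that $T$ is positive and has a holomorphic connection on the intersection of $Y^\circ$ with a neighborhood of the origin. Then $(D,m)$ is the discriminant of a finite reflection group $G\subset\GL(V)$. Moreover $E$ lifts to a linear vector field on $V$ with positive eigenvalues.
\end{thm}

\begin{lem}\label{average}
Under these hypotheses $T$ has a $\Gamma$-invariant torsion-free homogeneous connection $\nabla$.
\end{lem}

\begin{proof}
Restrict the given connection to the preimage of a small ball in $X$, and average it over the compact group $S^1\times\Gamma$. The result is holomorphic and $S^1$-invariant, so it is invariant under all $\lambda\in\CC^*$ with $|\lambda|\le1$. It thus extends to a $\CC^*$-invariant connection $\nabla$ on $Y^\circ$. If $v_j$ denotes the lift of $h\p_{x_j}$, then the functions $dx_k(\nabla_{v_i}v_j)$ are homogeneous, hence regular. So $\nabla$ is algebraic. Finally, subtract half of its torsion.
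\end{proof}

Let $0=T_0\subset T_1\subset\dots\subset T_s=T$ be the Harder--Narasimhan filtration, on a big open set $U$. Its graded pieces $Q_j=T_j/T_{j-1}$ have slopes $a_1>\dots>a_s>0$. As $\nabla$ is torsion-free, the endomorphism $A=\nabla_E-\Lie_E$ satisfies $Av=\nabla_vE$. The connection $\nabla$ need not be flat, so we first replace it by one that is.

\begin{prp}\label{flat}
The eigenvalues of $A$ are $a_1,\dots,a_s$. There is a $\Gamma$-invariant flat homogeneous connection $\nabla'$ on $T$ with $\nabla'_E-\Lie_E=A$, such that $B\colon v\mapsto\nabla'_vE$ is an automorphism of $T$. The $T_j$ are parallel for $\nabla$, and $\nabla'=\nabla$ if $s=1$.
\end{prp}

\begin{proof}
For $j<s$, the homomorphism
\[
T\otimes T_j\to T/T_j,\quad u\otimes v\mapsto\nabla_uv,
\]
vanishes by Lemma~\ref{vanish}, since $a_s+a_j>a_{j+1}$. So the $T_j$ are parallel, and $\nabla$ induces a connection on each $Q_j$. Its curvature is a homomorphism $T\otimes T\otimes Q_j\to Q_j$, which vanishes since $2a_s+a_j>a_j$.

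The endomorphism $A$ preserves the filtration. Let $F\subset Q_j$ be its generalized eigenbundle for an eigenvalue $c$. As a direct summand of a semistable bundle, $F$ has slope $a_j$. Composing the connection with the projection to $F$ gives a homogeneous connection on $F$, whose associated endomorphism is $A|_F$. By Lemma~\ref{trace}, $c=a_j$.

The $a_j$ being distinct, the generalized eigenbundles of $A$ on $T$ split the filtration. This identifies $T$ with $\bigoplus_jQ_j$, compatibly with $A$ and $\CC^*\times\Gamma$. Let $\nabla'$ be the direct sum of the flat connections on the $Q_j$.

The difference $\Sigma(u,v)=\nabla_uv-\nabla'_uv$ is a homomorphism $T\otimes T\to T$. By Lemma~\ref{vanish} it maps $T_j\otimes T$ into $T_{j-1}$, because $a_j+a_s>a_j=\mu_{\max}(T/T_{j-1})$. Hence $Bv=Av-\Sigma(v,E)$ preserves the filtration and agrees with $A$ on each $Q_j$. Since $a_j\ne0$, it is invertible.
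\end{proof}

Let $V$ be the space of $\nabla'$-parallel vector fields near a base point of $U\setminus\pi^{-1}(D)$, with basis $e_1,\dots,e_\ell$. Define functions $y_k$ by
\begin{equation}\label{coordinates}
E=\sum_ky_ke_k,\quad\text{so that}\quad B=\sum_ke_k\otimes dy_k.
\end{equation}
We view $y=(y_1,\dots,y_\ell)$ as a map to $V$. It can be continued along every path in $U$, and it is everywhere a local isomorphism because $B$ is invertible.

\begin{lem}\label{polynomial}
There are polynomials $p_1,\dots,p_\ell\in\CC[V]$ with $x_j=p_j(y)$.
\end{lem}

\begin{proof}
The homogeneous connection $\nabla''=B^{-1}\circ\nabla'\circ B$ has the coordinate vector fields $\p_{y_k}=B^{-1}e_k$ as parallel sections. The $n$th covariant derivative of $x_j$ with respect to $\nabla''$ is a homomorphism $T^{\otimes n}\to\OO(w_j)$, whose components are the $n$th partial derivatives of $x_j$ with respect to $y$. By Lemma~\ref{vanish} it is zero once $na_s>w_j$.
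\end{proof}

\begin{proof}[Proof of Theorem~\ref{uniformization}]
The complement of $U'=\pi(U)$ in $X$ has codimension $\ge2$. The connection $\nabla'$ descends to $U'\setminus D$. Let $G\subset\GL(V)$ be its monodromy group there, so that the branches of $y$ on $U'\setminus D$ are the maps $g\circ y$ with $g\in G$. Continuing the identity $x=p(y)$ shows that the $p_j$ are $G$-invariant. They are algebraically independent, so $\CC(V)$ is a finite extension of $\CC(p_1,\dots,p_\ell)$. Therefore $G$ is finite.

Let $\varphi\in\CC[V]^G$. The function $\varphi(y)$ is single-valued on $U'\setminus D$. It is locally bounded along $U'\cap D$, since $y$ continues holomorphically throughout $U$. So it extends to an entire function on $X$. Being algebraic over $\CC(x_1,\dots,x_\ell)$, this function is a polynomial. Thus
\[
\CC[V]^G=\CC[p_1,\dots,p_\ell].
\]
It follows that $G$ is a reflection group with quotient map $p$. Near each point of $U$ we have $\pi=p\circ y$ with $y$ a local isomorphism, and $G$ is transitive on the fibers of $p$. So over $U'$ the maps $p$ and $\pi$ have the same local form. In particular they have the same branch divisor and ramification indices.

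Finally, $\Lie_E$ preserves $V$ and equals $-A$ on it, so $A$ is constant in the frame $e_1,\dots,e_\ell$. From $BE=\nabla'_EE=AE$ and \eqref{coordinates} we get $E(y)=Ay$. Thus $E$ lifts to a linear vector field with eigenvalues $a_j>0$. As $E(p_j)=w_jp_j$, we also have $p(0)=0$.
\end{proof}

\section{Symmetric Saito matrices}\label{symm}

In this section we prove Theorem~\ref{main} and Corollary~\ref{matrix}. We take all $m_i=2$. Let $K$ be a symmetric Saito matrix of $(D,0)$. We regard it as a symmetric bilinear form on $1$-forms, and write $K(\omega)$ for the vector field $K(\omega,-)$. Then $\omega\mapsto K(\omega)$ is an isomorphism from $\Omega^1_{X,0}$ to $\Der(-\log D)$.

Let $K=\sum_nK_n$ be the expansion of this tensor by degrees. Each $K_n$ is polynomial and symmetric. Its columns are logarithmic, because $h$ is homogeneous.

\subsection{The metric on the cover}

The following computation is as in \cite[\S3]{Sou14}.

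\begin{lem}\label{metric}
Each $K_n$ lifts to a homomorphism $T^*\otimes T^*\to\OO(n)$ on $Y^\circ$. Over a neighborhood of the origin, $K$ lifts to a non-degenerate holomorphic bilinear form on $T^*$.
\end{lem}

\begin{proof}
This is clear away from $D$. In the coordinates $(t_i,u_2,\dots,u_\ell)$ we have $dt_i=dh_i/2t_i$, so
\begin{equation}\label{normal}
K(dt_i,dt_i)=\frac{K(dh_i,dh_i)}{4h_i},\qquad K(dt_i,du_j)=\frac{K(dh_i,du_j)}{2t_i}.
\end{equation}
Both numerators are divisible by $h_i=t_i^2$, and the same holds for $K_n$. The determinant of the lift of $K$ is a unit times $\det K/h_i$, hence a unit.
\end{proof}

\subsection{Positivity}

\begin{lem}\label{negative}
For each $i$ there is an $n<0$ with $K_n(dh_i,dh_i)\notin\ideal{h_i^2}$.
\end{lem}

\begin{proof}
The vector field $\xi=K(dh_i/h_i)$ is holomorphic, since by symmetry $\xi(x_j)=K(dx_j)(h_i)/h_i$. Its part of degree $n$ is $\xi_n=K_n(dh_i/h_i)$. For $k\ne i$ we have
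\[
h_i\,\xi_n(h_k)=K_n(dh_i)(h_k)\in\ideal{h_k},
\]
so $\xi_n$ is tangent to $D_k$. If the lemma were false, then $\xi_n$ would also be tangent to $D_i$ for all $n<0$. The finite sum $\xi_-=\sum_{n<0}\xi_n$ would then be logarithmic. Write $\xi_-=K(\eta)$ and $E=K(\omega)$ with holomorphic $1$-forms $\eta$ and $\omega$. Using the symmetry of $K$ twice,
\[
\deg h_i=\frac{E(h_i)}{h_i}=\omega(\xi)=\eta(E)+\omega(\xi-\xi_-).
\]
Since the weights are positive, vector fields of degree $\ge0$ vanish at the origin. So the right hand side vanishes there, a contradiction.
\end{proof}

\begin{prp}\label{positive}
The bundle $T$ is positive.
\end{prp}

\begin{proof}
All graded pieces of $N$ have slope $\ge0$. By Lemmas~\ref{metric} and \ref{vanish}, $K_n$ vanishes on $N\otimes N$ for every $n<0$. Suppose that $T^+$ is tangent to some $D_i$. Then at a general point of $\{t_i=0\}$ the fiber of $N$ contains $dt_i$. Hence $K_n(dt_i,dt_i)$ vanishes on $\{t_i=0\}$ for all $n<0$. By \eqref{normal} this contradicts Lemma~\ref{negative}. So $T^+$ is transversal to every $D_i$, and Lemma~\ref{dichotomy}.\eqref{d1} applies.
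\end{proof}

\subsection{The Coxeter group}

\begin{proof}[Proof of Theorem~\ref{main}]
A Coxeter discriminant has a symmetric Saito matrix whose cokernel is a Gorenstein ring \cite[Lems.~1.3, 2.1, Thm.~2.7]{GMS12}. By \eqref{cokernels}, condition \eqref{m1} thus implies all the others. By Lemma~\ref{rings} each of \eqref{m4} and \eqref{m5} implies \eqref{m3}, which is equivalent to \eqref{m2} by Lemma~\ref{selfdual}.

Assume \eqref{m2}. The metric of Lemma~\ref{metric} has a Levi-Civita connection, and $T$ is positive by Proposition~\ref{positive}. By Theorem~\ref{uniformization}, $D$ is the discriminant of a finite reflection group $G\subset\GL(V)$, with all ramification indices equal to $2$.

By Lemma~\ref{metric}, $K$ lifts along $p$ to a $G$-invariant tensor $\tilde K$ near $0\in V$ which is holomorphic and non-degenerate outside codimension $2$. By Hartogs' theorem $\tilde K$ and its inverse extend. So $\tilde K(0)$ is a non-degenerate $G$-invariant symmetric bilinear form on $V^*$. A finite subgroup of $\OG_\ell(\CC)$ is conjugate in $\OG_\ell(\CC)$ to a subgroup of the maximal compact subgroup $\OG_\ell(\RR)$. Hence $G$ is a Coxeter group.
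\end{proof}

\begin{proof}[Proof of Corollary~\ref{matrix}]
By Saito's criterion $K$ is a Saito matrix, and we keep the notation of the preceding proof. A non-zero vector in $V^G$ would give a logarithmic vector field not vanishing at $0$, contrary to $K(0)=0$. So $V$ is a direct sum of pairwise non-isomorphic self-dual irreducible representations $V_k$. The form $\tilde K(0)$ is therefore the direct sum of non-degenerate forms on the $V_k^*$.

The lift of $E$ is linear and commutes with $G$, so it acts on each $V_k$ by a scalar $c_k>0$. Since $\tilde K$ has degree $-d$, so has its constant term. This forces $2c_k=d$ for all $k$. Thus $E=\frac d2\sum_ky_k\p_{y_k}$. It follows that $p_j$ has degree $2w_j/d$ in $y$, and that the coefficients of $\tilde K$ have degree $0$, so they are constant. It remains to choose coordinates which are orthonormal for $\tilde K$ and in which $G$ is real.
\end{proof}

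\begin{rmk}
The contravariant Christoffel symbols $\Gamma^{ij}_k=-\sum_sK^{is}\Gamma^j_{sk}$ of the metric $K$ satisfy $\sum_jK^{ij}\p_{x_j}(h)=2h\sum_j\Gamma^{ij}_j$. So \eqref{boundary} holds whenever they are polynomials. In particular, Corollary~\ref{matrix} classifies the weighted homogeneous polynomial Poisson brackets of hydrodynamic type whose metric vanishes at the origin and has squarefree determinant. They are the brackets of Coxeter orbit spaces.
\end{rmk}

\section{Complex reflection groups}\label{complex}

We return to arbitrary $m_i\ge2$, and assume the hypothesis of Theorem~\ref{crg} on logarithmic forms. For a free divisor it means that there are no non-zero logarithmic vector fields of negative degree. It holds for the discriminant of an irreducible reflection group, whose invariant vector fields vanish at $0\in V$. The following observation takes the place of Lemma~\ref{negative}.

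\begin{lem}\label{some}
If $\kappa>0$, then $T^+$ is transversal to at least one $D_i$.
\end{lem}

\begin{proof}
Otherwise $T^+=0$ by Lemma~\ref{dichotomy}.\eqref{d2}. Then $\mu(T)\le0$, contrary to \eqref{degree}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crg}.\eqref{c1}]
If $D$ is irreducible and $\kappa>0$, then $T$ is positive by Lemmas~\ref{some} and \ref{dichotomy}.\eqref{d1}. Given a connection, Theorem~\ref{uniformization} provides the group.

Conversely, let $(D,m)$ be the discriminant of $G$. Over $X\setminus\Sing D$ the maps $p$ and $\pi$ have the same local form. So the standard connection on $V$, which is $G$-invariant, induces one on $Y^\circ$. The density $|dx_1\wedge\dots\wedge dx_\ell|^2/|h|^{2-2/m}$ pulls back to a multiple of Lebesgue measure on $V$, so the unit ball in $X$ has finite mass. An element $\lambda\in(0,1)$ of $\CC^*$ strictly shrinks this ball and multiplies its mass by $\lambda^{2\kappa}$. Hence $\kappa>0$.
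\end{proof}

\begin{proof}[Proof of Theorem~\ref{crg}.\eqref{c2}]
The pull-back of $\nabla$ to $Y^\circ$ is $\Gamma$-invariant, and it is algebraic by the argument of Lemma~\ref{average}.

Assume $\kappa>0$. By Lemma~\ref{vanish}, the homomorphism $T^+\otimes T^+\to T/T^+$ given by $u\otimes v\mapsto\nabla_uv$ is zero. As $\nabla$ is torsion-free, $T^+$ is a foliation with totally geodesic leaves. By Lemma~\ref{some} it is transversal to some $D_i$. Choose affine coordinates for $\nabla$ centered at a general point $q$ of $\{t_i=0\}$. Since $\gamma_i$ preserves $\nabla$, it is a linear reflection in these coordinates. Let $\alpha$ be a constant vector field spanning its non-trivial eigenspace.

By transversality, $\alpha$ lies in $T^+$ along $\{t_i=0\}$. The straight lines in direction $\alpha$ through the points of $\{t_i=0\}$ are geodesics tangent to leaves, so they lie in leaves. They fill a neighborhood of $q$. Thus $\alpha$ is a parallel section of $T^+$ near $q$. By the identity theorem, the parallel sections of $T$ lying in $T^+$ form a local subsystem. It is non-zero and $\Gamma$-stable, so it defines a non-zero $G$-stable subspace. Since $G$ is irreducible, $T^+=T$.

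Now run the proof of Theorem~\ref{uniformization} with this $\nabla$. The $T_j$ are parallel and $\Gamma$-stable, so $s=1$ and $\nabla'=\nabla$. The finite reflection group constructed there is therefore $G$.

Assume conversely that $G$ is finite. As $\nabla$ is flat and homogeneous, $A=\nabla E$ is parallel. It commutes with $G$, so it is a scalar, equal to $\kappa/\ell$ by Lemma~\ref{trace} and \eqref{degree}. If $\kappa=0$, then $E$ is a parallel vector field on $X\setminus D$, contrary to irreducibility. So $\kappa\ne0$, and the components $y_k$ of $E$ in a parallel frame are local coordinates with $E(y_k)=(\kappa/\ell)y_k$. As in the proof of Theorem~\ref{uniformization}, a non-zero $G$-invariant polynomial in $y$, homogeneous of degree $n>0$, gives a non-zero entire function $f$ on $X$. It satisfies $E(f)=(n\kappa/\ell)f$. Hence $\kappa>0$.
\end{proof}

Our argument stops at slope zero, where Lemma~\ref{polynomial} fails and theta functions should replace polynomials. The divisor of Example~\ref{examples}.\eqref{four} lies on this boundary, as do the discriminants of the simple elliptic singularities. We leave the corresponding classification open.

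\begin{qst}
Let $D$ be a germ of a free divisor with a symmetric Saito matrix. Assume that it is not a product, and that it is homogeneous for weights of which one is zero and the others are positive. Is $D$ the discriminant of an elliptic root system in the sense of K.~Saito?
\end{qst}

\end{document}
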